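# Homeomorphism of Polish spaces is a universal $\mathbf\Sigma^1_2$ equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of classifying Polish spaces up to homeomorphism. Every $\mathbf\Sigma^1_2$ equivalence relation is Borel reducible to homeomorphism of closed subsets of the Baire space. Every $\mathbf\Sigma^1_2$ quasi-order is Borel reducible to topological embeddability of one-dimensional $G_\delta$ subsets of the plane. Homeomorphism of countable Polish spaces is universal analytic, and so is homeomorphism of Polish spaces that fail to be locally compact at only one point. All results are proved in ZFC.

## 1. Introduction

A binary relation $R$ on a standard Borel space is *Borel reducible* to a relation $R'$ if there is a Borel map $f$ with $xRy\iff f(x)R'f(y)$. A member of a class of relations is *universal* if every member of the class is Borel reducible to it.

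### Previous results

The homeomorphism problem is understood for compact spaces. Homeomorphism of metrizable compacta is bireducible with the universal orbit equivalence relation of Polish group actions (Zielinski [Z]). For zero-dimensional compacta it is bireducible with graph isomorphism (Camerlo and Gao [CG]).

Kulikov [Ku] showed that homeomorphism of locally compact Polish spaces still reduces to an orbit equivalence relation, and that this fails if local compactness is allowed to fail at one point. Gao [G] showed that homeomorphism of countable metric spaces does not reduce to an orbit equivalence relation.

For arbitrary Polish spaces, counting quantifiers gives the upper bound $\mathbf\Sigma^1_2$, and the exact complexity has been open; see [N, §20] and [Ku]. The best lower bound I know of is that every analytic equivalence relation reduces to homeomorphism. It comes from a construction of Ferenczi, Louveau and Rosendal [FLR, Theorem 22]; see [Ku]. Topological embeddability has the same gap. It is $\mathbf\Sigma^1_2$, and on compacta it is a universal analytic quasi-order (Louveau and Rosendal [LR]).

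### New results

We close both gaps. Write $X\approx Y$ if $X$ and $Y$ are homeomorphic.

**Theorem A.** *Every $\mathbf\Sigma^1_2$ equivalence relation on a standard Borel space is Borel reducible to homeomorphism of closed subsets of $\omega^\omega$. Hence homeomorphism of Polish spaces is a universal $\mathbf\Sigma^1_2$ equivalence relation, already in dimension zero.*

In particular, homeomorphism is neither analytic nor $\mathbf\Pi^1_2$. It is strictly more complex than isomorphism of separable Banach spaces, which is universal analytic [FLR].

**Theorem B.** *For every $\mathbf\Sigma^1_2$ quasi-order $Q$ on a standard Borel space there is a Borel assignment $x\mapsto X_x$ of one-dimensional $G_\delta$ subsets of the plane such that*
$$xQy\iff X_x\text{ embeds in }X_y\iff X_x\text{ embeds in }X_y\text{ as a closed set},$$
*and $X_x\approx X_y$ if and only if $xQy$ and $yQx$. Hence topological embeddability of Polish spaces is a universal $\mathbf\Sigma^1_2$ quasi-order.*

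Dimension one is optimal here, since embeddability of zero-dimensional Polish spaces is a well-quasi-order [CPV].

**Theorem C.** *For an equivalence relation $E$ on a standard Borel space, the following are equivalent.*

1. *$E$ is analytic.*
2. *$E$ is Borel reducible to homeomorphism of countable Polish spaces.*
3. *$E$ is Borel reducible to homeomorphism of connected one-dimensional Polish spaces that are locally compact at all but one point.*
4. *$E$ is Borel reducible to homeomorphism of $\sigma$-compact Polish spaces.*

The implications (1)⇒(2) and (1)⇒(3) replace the non-reducibility theorems of Gao and Kulikov by the exact complexity. Section 8 gives consequences for single homeomorphism classes, computable Polish spaces, and conjugacy on the Baire space.

### Method

Our construction has parallels with two devices of Camerlo, Marcone and Motto Ros [CMM, §§4–5]. The first is to place a tree in a complete space so that a detectable limit point appears exactly when the tree is ill-founded. The second is to glue on pieces that can be recognized by an invariant occurring nowhere else. They use these devices to study distance sets and isometry.

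Here the tree is determined by a *map* between two spaces: it is generated by the positions of the glued pieces that the map displaces. Continuity forces this tree to be well-founded. The assertion that a homeomorphism exists thereby expresses "there is a well-founded tree such that …", which is a $\mathbf\Sigma^1_2$ quantifier.

To pass from sets to relations we prove a normal form for $\mathbf\Sigma^1_2$ quasi-orders. It is modelled on the normal form for analytic quasi-orders in [LR] and on Rosendal's treatment of $K_\sigma$ relations [R].

## 2. Conventions and upper bounds

Polish spaces are coded by the Effros Borel space $F(\mathbb U)$ of nonempty closed subsets of the Urysohn space. This coding is Borel equivalent to the coding by distance matrices of dense sequences [CMM, §2]. A Borel family of closed subsets of a fixed Polish space $W$ gives a Borel map into $F(\mathbb U)$, because $W$ embeds in $\mathbb U$ as a closed set.

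A *tree* is a possibly empty set of finite sequences closed under initial segments. Its set of infinite branches is $[T]$, and $T$ is *well-founded* if $[T]=\emptyset$. Juxtaposition denotes concatenation.

**Lemma 2.1.**

(a) *Homeomorphism and embeddability are $\mathbf\Sigma^1_2$ relations on $F(\mathbb U)$.*

(b) *If $x\mapsto X_x$ is Borel and every $X_x$ is $\sigma$-compact, then $\{(x,y):X_x\approx X_y\}$ is analytic.*

*Proof.* (a) Choose a dense sequence $(a_n)$ in $X$ in a Borel way, and let $(b_n)$ be a sequence in $Y$. The assignment $a_n\mapsto b_n$ extends to a continuous map $g:X\to Y$ exactly when, for every $\alpha\in\omega^\omega$,
$$(a_{\alpha(n)})_n\text{ is Cauchy}\implies(b_{\alpha(n)})_n\text{ is Cauchy}.$$
The map $g$ is a homeomorphism exactly when $(b_n)$ is dense and the converse implication also holds. It is an embedding exactly when, for all $\alpha,\beta$ with $(a_{\alpha(n)})_n$ Cauchy,
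$$d(b_{\alpha(n)},b_{\beta(n)})\to0\implies d(a_{\alpha(n)},a_{\beta(n)})\to0.$$
These conditions are coanalytic. Quantifying existentially over $(b_n)$ proves (a).

(b) By Saint Raymond's theorem on Borel sets with $K_\sigma$ sections [Ke, 35.46], we can write $X_x=\bigcup_nL_n(x)$ with $L_n(x)$ compact and Borel in $x$. Then $X_x\approx X_y$ if and only if there are compact sets $\Gamma_n\subseteq X_x\times X_y$ such that:

- the two projections of $\Gamma_n$ contain $L_n(x)$ and $L_n(y)$ respectively;
- for every $n$ and rational $\varepsilon>0$ there is a rational $\delta>0$ such that, for all $m$, all $(a,b)\in\Gamma_n$ and all $(a',b')\in\Gamma_m$,
$$d(a,a')<\delta\Rightarrow d(b,b')\le\varepsilon,\qquad d(b,b')<\delta\Rightarrow d(a,a')\le\varepsilon.$$

Indeed, these conditions make $\bigcup_n\Gamma_n$ the graph of a homeomorphism. Conversely, given a homeomorphism $g$, let $\Gamma_n$ be its graph over $L_n(x)\cup g^{-1}(L_n(y))$. The conditions are Borel in $(x,y,(\Gamma_n)_n)$, which proves (b). ∎

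For the lower bounds we may assume that the given relation is on $2^\omega$: identify its domain with a Borel subset of $2^\omega$ and add the diagonal.

## 3. A normal form

In §§3–6, $Q$ is a quasi-order on $2^\omega$ and $\Omega$ is a tree. We treat two cases at once.

- **General case:** $Q$ is $\mathbf\Sigma^1_2$ and $\Omega=\omega^{<\omega}$.
- **Analytic case:** $Q$ is analytic and $\Omega=\{\emptyset\}\cup\{m0^n:m,n\in\omega\}$. Here $[\Omega]$ is countable.

**Lemma 3.1.** *There are trees $T_e\subseteq\Omega$, for $e\in(2^\omega)^3$, such that $\{e:s\in T_e\}$ is clopen for each $s$, and*
$$xQy\iff\exists z\in2^\omega\ \big(T_{(x,y,z)}\text{ is well-founded}\big).$$

*Proof.* In the general case, $Q$ is the projection of a coanalytic set $G\subseteq(2^\omega)^3$. Take the sections $T_e$ of a tree representing the analytic complement of $G$. Whether $s\in T_e$ depends on finitely many bits of $e$, and $T_e$ is well-founded exactly when $e\in G$.

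In the analytic case, $Q$ is the projection of a $G_\delta$ set $G\subseteq(2^\omega)^3$. Write $G=\bigcap_m\bigcup_nV_{m,n}$, with $V_{m,n}$ clopen and increasing in $n$. Put $T_e=\{\emptyset\}\cup\{m0^n:e\notin V_{m,n}\}$. Again $T_e$ is well-founded exactly when $e\in G$. ∎

A *test* is a pair $t=(C,u)$, where $C\subseteq\Omega$ is finite and $u\in2^{<\omega}$. There are countably many tests. We say that $t$ *avoids* a tree $T$ if $C\cap T=\emptyset$. Define
$$A_{t,0}=\{x\in2^\omega:u\subseteq x\},$$
$$A_{t,j+1}=A_{t,j}\cup\{y:\exists x\in A_{t,j}\ \exists z\ \ (C\cap T_{(x,y,z)}=\emptyset)\}.$$
These sets increase with $j$. They are clopen, because $C$ is finite and projections of clopen subsets of $(2^\omega)^3$ are clopen.

**Lemma 3.2.**

(a) *If $xQy$, there is a well-founded tree $T\subseteq\Omega$ such that $x\in A_{t,j}\Rightarrow y\in A_{t,j+1}$ for all $j$ and all tests $t$ avoiding $T$.*

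(b) *Suppose there are a well-founded tree $T\subseteq\Omega$ and $k\in\omega$ such that $x\in A_{t,0}\Rightarrow y\in A_{t,k}$ for all tests $t$ avoiding $T$. Then $xQy$.*

*Proof.* For (a), take a well-founded tree of the form $T=T_{(x,y,z)}$.

For (b), write $\Omega\setminus T$ as an increasing union of finite sets $C_n$. Let $H_n$ be the set of tuples $(x_0,\dots,x_k,z_1,\dots,z_k)\in(2^\omega)^{2k+1}$ such that $x_0|n=x|n$, $x_k=y$, and for each $1\le i\le k$,
$$x_{i-1}=x_i\quad\text{or}\quad C_n\cap T_{(x_{i-1},x_i,z_i)}=\emptyset.$$
The sets $H_n$ are compact and decreasing. The hypothesis applied to the test $(C_n,x|n)$ shows that $H_n\neq\emptyset$.

Take a tuple in $\bigcap_nH_n$. Then $x_0=x$ and $x_k=y$. For each $i$, either $x_{i-1}=x_i$, or $T_{(x_{i-1},x_i,z_i)}$ is contained in $T$ and so is well-founded. In both cases $x_{i-1}Qx_i$. Transitivity gives $xQy$. ∎

## 4. A matching problem

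Let
$$S=\{0^j:j\in\omega\}\cup\{0^j1s:j\in\omega,\ s\in\Omega\},\qquad B=[S].$$
Thus $B$ consists of $0^\omega$ and the points $0^j1a$ with $a\in[\Omega]$.

We define a countable set $D$ of *tokens*. Each token $d$ has a position $\operatorname{pos}(d)\in S$ and a colour $\operatorname{col}(d)$. The set of colours is the disjoint union of $S$ and the set of tests. We identify this set with $\{1,2,3,\dots\}$.

| Token | Indices | Position | Colour |
|---|---|---|---|
| *pin* $p_\sigma$ | $\sigma\in S$ | $\sigma$ | $\sigma$ |
| *reserve* $r_{t,j,s}$ | $t=(C,u)$ a test, $j\in\omega$, $s\in C$ | $0^j1s$ | $t$ |
| *signal* $v_{t,j}$ | $t$ a test, $j\in\omega$ | $0^j$ | $t$ |

Each pin is the only token of its colour. A token at position $0^j$ or $0^j1s$ has *level* $\operatorname{lev}(d)=j$.

For $x\in2^\omega$, let $D_x$ consist of all pins, all reserves, and those signals $v_{t,j}$ for which $x\in A_{t,j}$. For each token $d$, the set $\{x:d\in D_x\}$ is clopen.

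For tokens $d_n$ and $b\in B$, write $d_n\to b$ if, for every $m$, we have $b|m\subseteq\operatorname{pos}(d_n)$ for all large $n$. For $F\subseteq D$, let $S(F)$ be the tree of initial segments of positions of members of $F$. The following facts are immediate.

- **(F1)** $d_n\to0^\omega$ if and only if $\operatorname{lev}(d_n)\to\infty$.
- **(F2)** If $d_n\to0^j1a$, then $\operatorname{lev}(d_n)=j$ for all large $n$.
- **(F3)** Some sequence in $F$ converges to $b$ if and only if $b\in[S(F)]$.

Call $h:D_x\to D_y$ *admissible* if it is injective, preserves colours, and satisfies
$$d_n\to b\iff h(d_n)\to b\tag{$*$}$$
for every sequence $(d_n)$ in $D_x$ and every $b\in B$. If $D_x$ is split into two parts, it suffices to check $(*)$ for sequences lying in a single part.

**Proposition 4.1.** *There is an admissible map $D_x\to D_y$ if and only if $xQy$. If $xQy$ and $yQx$, there is an admissible bijection $D_x\to D_y$.*

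*Proof.* **From $xQy$ to an admissible map.** Take $T$ from Lemma 3.2(a). For each test $t=(C,u)$ that does not avoid $T$, choose $s_t\in C\cap T$. Define $h$ on $D_x$ by
$$\begin{aligned}
h(v_{t,j})&=v_{t,j+1}&&\text{if $t$ avoids $T$},\\
h(v_{t,j})&=r_{t,2j,s_t}&&\text{if $t$ does not avoid $T$},\\
h(r_{t,j,s_t})&=r_{t,2j+1,s_t}&&\text{if $t$ does not avoid $T$},
\end{aligned}$$
and let $h$ fix all other tokens. This map is injective and preserves colours. It takes values in $D_y$ by the choice of $T$.

Let $M$ consist of all signals and all reserves of the form $r_{t,j,s_t}$. Off $M$, the map $h$ is the identity. It sends $M\cap D_x$ into $M$, and
$$\operatorname{lev}(d)\le\operatorname{lev}(h(d))\le2\operatorname{lev}(d)+1.$$
By (F1), condition $(*)$ holds for $b=0^\omega$. Moreover,
$$S(M)\subseteq\{0^j:j\in\omega\}\cup\{0^j1s:j\in\omega,\ s\in T\}.$$
Since $T$ is well-founded, $0^\omega$ is the only branch of this tree. By (F3), for sequences in $M\cap D_x$ and $b\ne0^\omega$, both sides of $(*)$ are false. So $h$ is admissible.

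**From an admissible map to $xQy$.** Let $h:D_x\to D_y$ be admissible, and put
$$F=\{h(d):d\in D_x,\ \operatorname{lev}(d)=0,\ \operatorname{lev}(h(d))>0\}.$$
We claim that $S(F)$ is well-founded. Otherwise, by (F3), there are tokens $d_n$ of level $0$ with $h(d_n)\in F$ and $h(d_n)\to b$ for some $b\in B$. By $(*)$, $d_n\to b$. By (F1) and (F2), $b$ has the form $1a$. Then (F2) says that $h(d_n)$ eventually has level $0$, a contradiction.

Choose $k$ with $0^{k+1}\notin S(F)$. Every member of $F$ has level at most $k$. The tree
$$T=\{s\in\Omega:0^j1s\in S(F)\text{ for some }j\le k\}$$
is a finite union of well-founded trees, so it is well-founded.

We check the hypothesis of Lemma 3.2(b). Let $t=(C,u)$ avoid $T$, and let $x\in A_{t,0}$. If $y\in A_{t,0}$, then $y\in A_{t,k}$. Otherwise, $D_x$ has exactly $|C|+1$ tokens of colour $t$ and level $0$, whereas $D_y$ has exactly $|C|$. Since $h$ is injective and preserves colours, $F$ contains a token of colour $t$.

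This token cannot be a reserve $r_{t,j,s}$, since then $s\in C\cap T$. So it is a signal $v_{t,j}\in D_y$ with $j\le k$. Hence $y\in A_{t,j}\subseteq A_{t,k}$. Lemma 3.2(b) now gives $xQy$.

**Bijections.** Let $h:D_x\to D_y$ and $h':D_y\to D_x$ be admissible. The Schröder–Bernstein construction gives a bijection $D_x\to D_y$ that agrees with $h$ on one part of $D_x$ and with $(h')^{-1}$ on the rest. It preserves colours and satisfies $(*)$ on each part, so it is admissible. ∎

## 5. Zero-dimensional spaces

### Realizations

A *realization* is a Polish space $W$, partitioned into $B$ and sets $W_d$ for $d\in D$, such that:

- **(R1)** $B$ has its usual topology, and each $W_d$ is nonempty and clopen;
- **(R2)** $W_d\approx W_{d'}$ whenever $d$ and $d'$ have the same colour;
- **(R3)** if $w_n\in W_{d_n}$ and $b\in B$, then $w_n\to b$ if and only if $d_n\to b$.

Put
$$W(x)=B\cup\bigcup_{d\in D_x}W_d.$$
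This is a closed subset of $W$. The map $x\mapsto W(x)$ is Borel, since for each open $O\subseteq W$ the set $\{x:W(x)\cap O\ne\emptyset\}$ is open.

**Lemma 5.1.** *Let $W$ be a realization.*

(a) *If $xQy$, then $W(x)$ embeds in $W(y)$ as a closed set. If also $yQx$, then $W(x)\approx W(y)$.*

(b) *Let $g:W(x)\to W(y)$ be an embedding. Suppose there is a colour-preserving injection $h:D_x\to D_y$ with $g(W_d)\cap W_{h(d)}\neq\emptyset$ for all $d\in D_x$. Then $xQy$.*

*Proof.* (a) Let $h:D_x\to D_y$ be admissible. Define $g$ to be the identity on $B$ and a homeomorphism $W_d\to W_{h(d)}$ on each $W_d$. By (R1), the range of $g$ is closed, and $g$ and its inverse are continuous at points outside $B$. They are continuous at points of $B$ by (R3) and $(*)$. If $h$ is onto, so is $g$. Now apply Proposition 4.1.

(b) Choose $w_d\in W_d$ with $g(w_d)\in W_{h(d)}$. Since $h$ preserves colours, it fixes every pin. For $b\in B$ we have $p_{b|n}\to b$. By (R3), both $w_{p_{b|n}}$ and $g(w_{p_{b|n}})$ converge to $b$. Hence $g(b)=b$. Since $g$ is an embedding,
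$$d_n\to b\iff w_{d_n}\to b\iff g(w_{d_n})\to b\iff h(d_n)\to b.$$
So $h$ is admissible, and Proposition 4.1 gives $xQy$. ∎

### Countable markers

Write $X^{(n)}$ for the $n$th Cantor–Bendixson derivative of $X$. A point has *rank* $n$ if it lies in $X^{(n)}\setminus X^{(n+1)}$.

For $c\ge0$, let $Z_c\subseteq2^\omega$ be the compact set of binary sequences with at most $c$ nonzero entries. For $c\ge1$, let
$$K_c=Z_c\cup\{a\in\omega^\omega:a\text{ has at most one nonzero entry}\}.$$
This is a countable closed subset of $\omega^\omega$. We have $K_c^{(1)}=Z_c^{(1)}=Z_{c-1}$. Therefore $K_c^{(c)}=\{0^\omega\}$, and $0^\omega$ has rank $c$.

The point $0^\omega$ is the only point of $K_c$ without a compact neighbourhood. Indeed, each of its neighbourhoods contains an infinite closed discrete set $\{0^nm0^\omega:m\ge1\}$. If $a\in K_c$ has its first nonzero entry at $n$, the members of $K_c$ extending $a|(n+1)$ form either a singleton or a closed subset of $Z_c$.

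### Proof of Theorem A and of (1)⇒(2) in Theorem C

Use the countable alphabet $\Lambda=\omega\sqcup D$, so that $\Lambda^\omega\approx\omega^\omega$. Put
$$W_d=\{\operatorname{pos}(d)\,d\,a:a\in K_{\operatorname{col}(d)}\},\qquad w_d=\operatorname{pos}(d)\,d\,0^\omega,$$
and let $W=B\cup\bigcup_{d\in D}W_d$.

The set $W$ is closed in $\Lambda^\omega$. A point of its closure that contains a letter $d\in D$ lies in the closed set $W_d$. A point of its closure with no such letter has all its initial segments in $S$, and so lies in $B$.

Conditions (R1) and (R2) are clear. For $w\in W_d$ and $b\in B$, we have $w|m=b|m$ exactly when $b|m\subseteq\operatorname{pos}(d)$. This gives (R3), so $W$ is a realization.

Since the sets $W_d$ are open, the ranks and local compactness of their points in $W(x)$ can be computed inside $W_d$. Each $b\in B$ is the limit of the points $w_{p_{b|n}}$. Their ranks are pairwise distinct, so they tend to infinity. Thus $b\in W(x)^{(c)}$ for every finite $c$. It follows that, for every colour $c$,
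$$\{w_d:d\in D_x,\ \operatorname{col}(d)=c\}$$
is exactly the set of points of $W(x)$ that have rank $c$ and have no compact neighbourhood.

Consequently, any homeomorphism $g:W(x)\to W(y)$ induces a colour-preserving bijection $h:D_x\to D_y$ with $g(w_d)=w_{h(d)}$. Apply Lemma 5.1(b) to $g$ and to $g^{-1}$. Together with Lemma 5.1(a), this gives
$$W(x)\approx W(y)\iff xQy\text{ and }yQx.$$

When $Q$ is an equivalence relation, $x\mapsto W(x)$ is therefore a Borel reduction of $Q$ to homeomorphism. The general case, with Lemma 2.1(a), proves Theorem A. In the analytic case $B$ is countable, and hence so is $W$. This proves (1)⇒(2) in Theorem C. ∎

## 6. Embeddability

For $n\ge3$, let $N_n$ be the topological graph obtained from a cycle of length $n$ by doubling every edge. It is a planar continuum without cut points, and all its $n$ vertices have degree $4$.

**Lemma 6.1.** *Every embedding $N_m\to N_n$ is onto. In particular, one exists only if $m=n$.*

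*Proof.* The image $H$ is a union of simple closed curves, so it is a subgraph of $N_n$. Since $H\approx N_m$, every vertex of $H$ has degree $2$ or $4$ in $H$, and some vertex has degree $4$.

Suppose $H\ne N_n$. Then there are adjacent vertices $v,w$ of $N_n$ with $\deg_Hv=4$ and $\deg_Hw<4$. Both edges from $v$ to $w$ lie in $H$, so they are the only edges of $H$ at $w$. Thus $v$ is a cut point of $H$, a contradiction. Counting points of degree $4$ gives $m=n$. ∎

**Proof of Theorem B.** Work in the general case. The subspace $Y=B\cup\{w_d:d\in D\}$ of the realization in §5 is zero-dimensional, so we may identify it with a subset of $\mathbb R\times\{0\}$. Each $w_d$ is isolated in $Y$. Put
$$\rho_d=\operatorname{dist}(w_d,Y\setminus\{w_d\})>0.$$
Choose a copy $V_d$ of $N_{\operatorname{col}(d)+2}$ in the closed disc of radius $\rho_d/3$ about $w_d$. Let $V=B\cup\bigcup_dV_d$.

For $d\ne d'$ we have $|w_d-w_{d'}|\ge\max(\rho_d,\rho_{d'})$. Hence $V_d$ is at distance at least $\rho_d/3$ from $B$ and from every other $V_{d'}$. This gives (R1), and (R2) holds by construction. For $w\in V_d$ and $b\in B$,
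$$\tfrac23|w_d-b|\le|w-b|\le\tfrac43|w_d-b|,$$
which gives (R3).

Both $B$ and the topological sum $\bigcup_dV_d$ are Polish, so both are $G_\delta$ in the plane. Therefore $V$ is $G_\delta$ and is a realization. Each $V(x)$ is one-dimensional, by the countable closed sum theorem for dimension.

Let $g:V(x)\to V(y)$ be an embedding, and let $d\in D_x$. The nondegenerate connected set $g(V_d)$ cannot lie in $B$. So it meets one of the clopen sets $V_{h(d)}$, with $h(d)\in D_y$, and is contained in it. By Lemma 6.1, $g(V_d)=V_{h(d)}$, and the tokens $d$ and $h(d)$ have the same colour. Since $g$ is injective, so is $h$. Lemma 5.1(b) gives $xQy$.

With $X_x=V(x)$, the remaining assertions follow from Lemmas 5.1(a) and 2.1(a). ∎

## 7. One point of non-local compactness

We now finish the proof of Theorem C. The implications (2)⇒(4) and (3)⇒(4) are clear, and (4)⇒(1) is Lemma 2.1(b). It remains to prove (1)⇒(3).

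In the analytic case of §5, the space $W$ is countable and each $W(x)$ is infinite. Fix an enumeration of $W$ and list $W(x)$ in the induced order. This gives a Borel family of metrics on $\omega$, bounded by $1$, representing the spaces $W(x)$. So the following proposition suffices.

**Proposition 7.1.** *To each metric $\rho\le1$ on $\omega$ one can assign, in a Borel way, a connected one-dimensional Polish space $U_\rho$ that is locally compact at all but exactly one point, so that*
$$U_\rho\approx U_{\rho'}\iff(\omega,\rho)\approx(\omega,\rho').$$

*Proof.* **A fixed locally compact space.** For each $m$, take the cone with vertex $o_m$ over the one-point compactification of the discrete set $\omega\setminus\{m\}$. Remove the base endpoint of the limit segment, and call the result $P_m$. For $n\neq m$, let $a_{mn}$ be the base endpoint of the segment indexed by $n$. The space $P_m$ is locally compact, and $\{a_{mn}:n\ne m\}$ is closed and discrete in it.

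Form $U$ from the topological sum of the $P_m$ as follows. For $m<n$, join $a_{mn}$ to $a_{nm}$ by a new arc. For all $m\ne n$, attach a further arc $J_{mn}$, parametrized by $[0,1]$, by identifying $J_{mn}(0)$ with $a_{mn}$. The new arcs form a locally finite family. So $U$ is a locally compact, connected, one-dimensional Polish space.

Each permutation $\pi$ of $\omega$ induces a homeomorphism $\hat\pi$ of $U$ with $\hat\pi(J_{mn}(r))=J_{\pi m,\pi n}(r)$. Conversely, for every homeomorphism $g$ of $U$ there is a permutation $\pi$ such that
$$g(J_{mn}(1))=J_{\pi m,\pi n}(1)\qquad(m\ne n).\tag{1}$$

To see this, remove all the vertices $o_m$. The remaining path components are the open limit segments and one H-shaped set for each pair $\{m,n\}$. Hence the $o_m$ are the only points of $U$ that are a common endpoint of four otherwise disjoint arcs. So $g(o_m)=o_{\pi m}$ for some permutation $\pi$. The closure of the H-shaped set for $\{m,n\}$ is a finite tree with endpoints $o_m,o_n,J_{mn}(1),J_{nm}(1)$. In this tree, $J_{mn}(1)$ is the other endpoint adjacent to the same branch point as $o_m$. This proves (1).

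**Adding a point.** For $m\neq n$, put $\varepsilon_\rho(m,n)=2^{-m}\rho(m,n)$. Define a continuous function $\varphi:U\to(0,1]$ by
$$\varphi(J_{mn}(r))=1-r+r\,\varepsilon_\rho(m,n),$$
with $\varphi=1$ off these arcs. Fix a complete compatible metric $\delta$ on $U$, and let $\delta_\rho(u,v)=\delta(u,v)+|\varphi(u)-\varphi(v)|$. On $U_\rho=U\cup\{*\}$ define
$$d_\rho(u,*)=\varphi(u),\qquad d_\rho(u,v)=\min\{\delta_\rho(u,v),\ \varphi(u)+\varphi(v)\}.$$

This is a metric because $\varphi$ is positive and $1$-Lipschitz for $\delta_\rho$. It induces the original topology on $U$. It is also complete. Indeed, $\varphi$ converges along any $d_\rho$-Cauchy sequence in $U$. If the limit is $0$, the sequence tends to $*$, and otherwise the sequence is $\delta$-Cauchy. The distances on a fixed countable dense subset of $U$ are Borel functions of $\rho$.

For $0<\eta<1$, the set $\{u:\varphi(u)=\eta\}$ is infinite, closed and discrete in $U_\rho$. Thus $*$ lies in the closure of $U$ and has no compact neighbourhood. So $U_\rho$ is connected, and $*$ is its only point of non-local compactness. It is one-dimensional by the countable closed sum theorem. Also,
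$$J_{m_in_i}(r_i)\to*\iff r_i\to1\text{ and }\varepsilon_\rho(m_i,n_i)\to0.\tag{2}$$

**The equivalence.** We have $\varepsilon_\rho(m_i,n_i)\to0$ exactly when, for each $m$ occurring infinitely often among the $m_i$, the subsequence $(n_i)_{m_i=m}$ converges to $m$ in $(\omega,\rho)$. Therefore a permutation $\pi$ is a homeomorphism $(\omega,\rho)\to(\omega,\rho')$ if and only if
$$\varepsilon_\rho(m_i,n_i)\to0\iff\varepsilon_{\rho'}(\pi m_i,\pi n_i)\to0\tag{3}$$
for all sequences with $m_i\ne n_i$.

If $\pi$ satisfies (3), then by (2) the map $\hat\pi$ extends to a homeomorphism $U_\rho\to U_{\rho'}$. Conversely, a homeomorphism $U_\rho\to U_{\rho'}$ must fix $*$, so it restricts to a homeomorphism of $U$. The permutation given by (1) then satisfies (3), by (2) with $r_i=1$. ∎

## 8. Consequences

**Corollary 8.1.** *Some closed subset of $\omega^\omega$ has a homeomorphism class that is $\mathbf\Sigma^1_2$-complete under Borel reductions.*

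*Proof.* Let $P\subseteq2^\omega$ be $\mathbf\Sigma^1_2$-complete, and fix $x_0\in P$. Apply Theorem A to the relation "$x=y$ or $x,y\in P$". Then $x\in P$ if and only if $W(x)\approx W(x_0)$. ∎

Homeomorphism of compact computable metric spaces is complete for $\Sigma^1_1$ equivalence relations on $\omega$ [N, Theorem 20.2]. Index sets of homeomorphism are studied further in [BKS, §9]. Without compactness the answer is one projective level higher.

**Corollary 8.2.** *Every lightface $\Sigma^1_2$ equivalence relation on $\omega$ is computably reducible to homeomorphism of computable Polish spaces. The index set of homeomorphic pairs of computable Polish spaces is $\Sigma^1_2$-complete.*

*Proof.* Given such a relation $E$, let $xQy$ mean that $x=y$, or that $0^m1\subseteq x$ and $0^n1\subseteq y$ for some $m,n$ with $mEn$. This is a lightface $\Sigma^1_2$ equivalence relation, so the representing tree in Lemma 3.1 can be taken computable.

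Boolean operations and projections are computable on finite codes of clopen sets. Hence the sets $A_{t,j}$ are uniformly computable. With computable numberings of tokens and colours, the pruned tree of initial segments of $W(x)$ is decidable uniformly in $x$. Taking leftmost branches through nodes as a dense sequence, the spaces $W(0^n1^\omega)$ are uniformly computable Polish spaces. They give the required reduction.

For hardness of the index set, take $E$ with a $\Sigma^1_2$-complete class. The upper bound follows from the formulas in Lemma 2.1(a). ∎

**Corollary 8.3.** *Topological conjugacy on $\omega^\omega$, restricted to the involutions induced by automorphisms of the tree $\omega^{<\omega}$, is a universal $\mathbf\Sigma^1_2$ equivalence relation.*

*Proof.* For nonempty closed $X\subseteq\omega^\omega$, let $\iota_X(a,z)=(a,-z)$ on $X\times\mathbb Z^\omega$. Every node of the tree of $X\times\mathbb Z^\omega$ has infinitely many immediate successors. Listing them in a fixed order identifies this tree with $\omega^{<\omega}$, in a way that is Borel in $X$. Under this identification, $\iota_X$ is induced by a tree automorphism.

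If $g:X\to Y$ is a homeomorphism, then $g\times\mathrm{id}$ conjugates $\iota_X$ to $\iota_Y$. Conversely, a conjugacy maps the fixed-point set $X\times\{0\}$ onto $Y\times\{0\}$. Now apply Theorem A. The upper bound follows as in Lemma 2.1(a), using a dense sequence closed under the first involution. ∎
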